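\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}\newcommand{\II}{\mathbf I}
\newcommand{\sS}{\mathscr S}\newcommand{\sT}{\mathscr T}
\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sh}{Sh}
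\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\End}{End}

\title[The isogeny theorem for adjoint Shimura varieties]{The isogeny theorem for adjoint Shimura varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the isogeny theorem of Tate, Zarhin and de~Jong for $\mu$-ordinary points of an arbitrary adjoint Shimura variety, over finitely generated fields of large characteristic. This includes the Shimura varieties of types $E_6$ and $E_7$. In particular, a $\mu$-ordinary point with Zariski-dense Galois image is determined, up to Hecke correspondences, by one $\ell$-adic Galois representation or by its $F$-isocrystal. The proof combines the compatibility theorem of Huryn--Kedlaya--Klevdal--Patrikis \cite{HKKP} with a rationality theorem for the relative position of monodromy invariants in a compatible system.
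\end{abstract}
\maketitle

\section{Introduction}

Tate proved in 1966 that two abelian varieties over a finite field are isogenous once their $\ell$-adic Galois representations are isomorphic \cite{Tate}. Zarhin \cite{Zarhin} and Mori extended this to finitely generated fields of characteristic $p$, and de~Jong \cite{dJ98} proved the version for $\ell=p$. If Shimura varieties are moduli spaces of motives, then the Tate conjecture predicts the same for all of them: the realizations of a point should determine it up to Hecke correspondences. This prediction does not mention motives, so one can try to prove it even for the Shimura varieties of non-abelian type, where no motives are known.

The objects needed to state it have recently become available. For almost all $p$, integral canonical models were constructed by Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}. Klevdal--Patrikis \cite{KP} and Huryn--Kedlaya--Klevdal--Patrikis \cite{HKKP} showed that the canonical adjoint $\ell$-adic local systems and $F$-isocrystals on the special fibers form a compatible system. For ordinary points over \emph{finite} fields, a form of the isogeny theorem follows from the existence of canonical lifts \cite[Theorem 1.7]{BST}. Madapusi and Youcis formulate a Tate conjecture for the self-isogenies of a single point and prove a $\mu$-ordinary case \cite[Conjecture 7.3.15, Theorem 7.4.22]{MY}. A proof for all points over finite fields, extending Kisin's theorem \cite{Kisin}, has been announced by Lee and Madapusi.

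Here we compare \emph{two} points over a function field. For abelian varieties $A$ and $B$, one reduces this to a statement about one point by passing to $A\times B$ and dividing by graphs of isomorphisms $A[\ell^n]\cong B[\ell^n]$. The quotients leave $\mathcal A_g\times\mathcal A_g$, but they stay in $\mathcal A_{2g}$. For a group of type $E_6$ or $E_7$, no Shimura variety plays the role of $\mathcal A_{2g}$. We replace this argument by one that starts from the compatibility theorem.

Let $(G,X)$ be a Shimura datum with $G$ adjoint, and fix a sufficiently small level. Let $\sS_v$ be the special fiber of the integral canonical model at a place $v\mid p$. Let $k$ be a finitely generated field of characteristic $p$. A point $x\in\sS_v(k)$ has realizations $\rho_{x,\ell}\colon\Gal_k\to G(\QQ_\ell)$ for $\ell\ne p$, and a $G$-$F$-isocrystal. For two points $x,y$ and any prime $\lambda$, including $\lambda=p$, let $\II_\lambda(x,y)$ be the $\QQ_\lambda$-scheme of isomorphisms between their $\lambda$-adic realizations. An \emph{isogeny} from $x$ to $y$ is a point above $(x,y)$ on the reduction of a Hecke correspondence, possibly of level divisible by $p$. Precise definitions are in \S\ref{s.statement}.

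\begin{thm}\label{thm:intro}
For all but finitely many $p$, the following holds. Let $x,y\in\sS_v(k)$ be $\mu$-ordinary points whose $\lambda$-adic realizations are isomorphic for every $\lambda$. After a finite extension of the constant field of $k$, there is a variety $\II(x,y)$ over $\QQ$ with
\[ \II(x,y)\otimes\QQ_\lambda\cong\II_\lambda(x,y)\qquad\text{for every prime }\lambda, \]
whose rational points are exactly the families of isomorphisms induced by isogenies.
\end{thm}

When the Galois image is large, one prime is enough.

\begin{cor}\label{cor:intro}
Let $p$ be as in Theorem \ref{thm:intro}, and let $\ell\ne p$.
\begin{enumerate}
\item Let $x,y\in\sS_v(k)$ be $\mu$-ordinary, and suppose that $\rho_{x,\ell}$ has Zariski-dense image in $G$. If $\rho_{x,\ell}$ and $\rho_{y,\ell}$ are conjugate under $G(\overline\QQ_\ell)$, or if the $G$-$F$-isocrystals of $x$ and $y$ are isomorphic, then $x$ and $y$ are isogenous.
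\item Suppose that $G$ is absolutely simple of type $E_7$. If $x_1,\dots,x_m\in\sS_v(k)$ are pairwise non-isogenous $\mu$-ordinary points with Zariski-dense $\ell$-adic images, then $\prod_i\rho_{x_i,\ell}$ has Zariski-dense image in $G^m$.
\end{enumerate}
\end{cor}

\begin{rmk}
The $\mu$-ordinary locus is open and dense in $\sS_v$, and the hypothesis concerns only $x$ and $y$, not their specializations. We do not treat the other Newton strata. The hypothesis enters through Lemmas \ref{lem:rigid} and \ref{lem:closed}. The excluded primes depend only on the Shimura datum and the level, but they are not explicit, because the integral models come from spreading out.
\end{rmk}

\subsection{Strategy of proof and overview}
Spread $x$ and $y$ out to maps from a variety $Z$, and choose a closed point $c\in Z$. The isomorphisms between the realizations at $c$ have a rational structure, which comes from special lifts. We must show that the isomorphisms extending over $Z$ are rational for it. Each rational isomorphism at $c$ gives a Hecke correspondence through $(x_c,y_c)$, along which it is invariant under monodromy. So the problem is to compare the monodromy invariants of one compatible system on $\sS_v\times\sS_v$ along several subvarieties through one point.

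Theorem \ref{thm:loops} does this: traces of products of the projectors onto such invariants are rational and independent of $\lambda$. It is an analogue, with coefficients, of the rationality question for Andr\'e's motivated cycles in characteristic $p$ \cite{Andre}. These traces span a ring. Using double covers of surfaces, we show that every element of this ring near $1$ is a rational number times a square in the ring. We then extract square roots indefinitely in the norm-one torus of an imaginary quadratic field, and conclude $2$-adically.

Several tools are borrowed. The computation of monodromy groups by moments is due to Larsen and Katz \cite{KatzL,KatzM}. It is classical that an isometry without eigenvalues $\pm1$ determines the discriminant of a quadratic space; this is the mechanism behind the Artin--Tate formula modulo squares. Enlarging a Shimura datum by a totally real field is a familiar device, used for instance in \cite{MY} to replace Kisin's twisting construction.

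In \S\ref{s.background} we collect background on coefficient objects, and in \S\ref{s.loops} we prove Theorem \ref{thm:loops}. In \S\ref{s.statement} we give the setup for Shimura varieties and the precise main theorem, which we prove in \S\ref{s.proof}.

\section{Background on coefficient objects}\label{s.background}

In \S\S\ref{s.background}--\ref{s.loops} the prime $p$ is odd. The letter $\lambda$ denotes any prime, and $\ell$ a prime different from $p$. Varieties are quasi-projective over $\overline\FF_p$, and points are closed points. All data are given over a finite field $\FF_q$, which we enlarge without comment.

\subsection{Compatible systems}
A \emph{$\lambda$-adic coefficient object} on a smooth variety is a lisse $\QQ_\lambda$-sheaf if $\lambda\ne p$, and an overconvergent $F$-isocrystal if $\lambda=p$. In the second case we take fibers and cohomology with coefficients in $\QQ_p^{\rm ur}$, and Frobenius means the linearized Frobenius. We use the following results for all $\lambda$.
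\begin{itemize}
\item[(C1)] The six operations, the trace formula, the theory of weights, the purity of intermediate extensions, and the geometric semisimplicity of pure objects. See \cite{Del,BBD} for $\lambda\ne p$ and \cite{AC,Abe} for $\lambda=p$.
\item[(C2)] A pure complex is determined up to semisimplification by its Frobenius traces. Intermediate extensions of pure objects with the same traces have the same traces. See \cite{Fuj}, \cite[\S4.3]{AC} and \cite[Appendix]{Abe}.
\item[(C3)] An absolutely irreducible coefficient object with determinant of finite order on a smooth variety is pure of weight $0$ and has a companion at every $\lambda$ \cite{Laf,Dri,Abe,KedII}.
\end{itemize}

\begin{defn}
A \emph{system} on a smooth connected variety is a family $L=(L_\lambda)$ of coefficient objects, pure of weight $0$, whose Frobenius traces are rational and independent of $\lambda$, together with a perfect symmetric pairing on each $L_\lambda$. It is \emph{admissible} if it has odd rank and is absolutely irreducible on the geometric fundamental group.
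\end{defn}

No relation between the pairings for different $\lambda$ is assumed. We usually drop $\lambda$ from the notation. For a smooth connected $Z$ mapping to the base, let $\Inv(Z)=H^0(Z,L)$ be the space of geometric invariants. The pairing is nondegenerate on it, by semisimplicity. Its dimension is the upper limit of the absolute value of the average trace over $Z(\FF_{q^i})$, so it is independent of $\lambda$. Applying this to $L\otimes L$ shows that admissibility can be checked for one $\lambda$.

\subsection{Hyperplane sections}
\begin{lem}\label{lem:bertini}
Let $L$ be a system on a smooth connected variety $P$ of dimension at least $2$. Consider a linear system on $P$ that defines an immersion on a dense open subset. Away from the base locus, a general member is irreducible, and $L$ and $L\otimes L$ have the same invariants on its smooth part as on $P$.
\end{lem}
\begin{proof}
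The geometric monodromy group of $L_2$ is a compact $2$-adic Lie group, so its Frattini subgroup is open. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou}, the corresponding finite cover stays irreducible over a general member. Hence the monodromy group of $L_2$ does not shrink.
\end{proof}

\section{Traces along loops}\label{s.loops}

\begin{defn}
Let $L$ be an admissible system on $P$. A \emph{loop} consists of points $x_0,x_1,\dots,x_k=x_0$ of $P$ and smooth connected varieties $Z_i\to P$, for $1\le i\le k$, with points $z_i^-$ above $x_{i-1}$ and $z_i^+$ above $x_i$. Let
\[ P_i\colon L_{x_{i-1}}\longrightarrow\Inv(Z_i)\longrightarrow L_{x_i} \]
be orthogonal projection at $z_i^-$ followed by evaluation at $z_i^+$. The \emph{trace} of the loop is $\tr(P_k\cdots P_1)$, a family of scalars indexed by $\lambda$.
\end{defn}

\begin{thm}\label{thm:loops}
The trace of a loop is a rational number independent of $\lambda$, including $\lambda=p$.
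\end{thm}

Call a loop \emph{simple} if $k=1$ and $\Inv(Z_1)$ is a line. If $t$ spans this line, the trace is $\ip{t(z_1^-)}{t(z_1^+)}/\ip tt$. Traces of simple loops are closed under multiplication, by external tensor product.

\begin{lem}\label{lem:simple}
The trace of any loop is a rational multiple of the trace of a simple loop.
\end{lem}
\begin{proof}
Let $m_i=\dim\Inv(Z_i)$, which we may assume positive, and let $m=\sum m_i$. Let $\Omega\subset\mathbb A^m$ be the complement of the diagonals. The system $L^{\boxtimes m}$, twisted by the sign character, descends to $(P^m\times\Omega)/S_m$. Its traces there are signed products of traces of $L$, and it is admissible. On
\[ Z=\Bigl(\prod_iZ_i^{m_i}\times\Omega\Bigr)\Big/\prod_iS_{m_i} \]
its invariants are spanned by $t=\bigotimes e_i$, where $e_i$ spans $\bigwedge^{m_i}\Inv(Z_i)$.

Take a point of $Z$ all of whose $Z_i$-coordinates are $z_i^+$. To get a second point, change the first $Z_i$-coordinate to $z_i^-$ for each $i$, and permute the corresponding $k$ coordinates of $\Omega$ cyclically. The two points have the same image. Contracting $e_i\otimes e_i$ along the other $m_i-1$ factors gives $\ip{e_i}{e_i}/m_i$ times the identity tensor of $\Inv(Z_i)$. So this simple loop has trace $(-1)^{k-1}\tr(P_k\cdots P_1)/\prod m_i$.
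\end{proof}

Let $R\subset\prod_{\ell\ne p}\QQ_\ell$ be the $\QQ$-span of the traces of all loops, with the $p$-component omitted. By Lemma \ref{lem:simple} it is a $\QQ$-algebra. We first prove $R=\QQ$, and treat $\lambda=p$ in \S\ref{ss.p}.

\subsection{Nodal curves on surfaces}
\begin{defn}
A \emph{nodal datum} consists of a smooth connected projective surface $Y$, an admissible system $L$ on a dense open $U\subset Y$, a reduced curve $D\subset Y$, and for each $\lambda$ a section $t$ of $L$ on the normalization of $D\cap U$. We require:
\begin{enumerate}
\item[(a)] $D\setminus U$ is finite, and the singularities of $D$ are nodes lying in $U$;
\item[(b)] $t$ spans the invariants on each component, and $\tau=\ip tt$ is the same on all components;
\item[(c)] for $\ell\ne p$, the section $t$ is fixed by the local fundamental group of $U$ at each point of $D\setminus U$.
\end{enumerate}
The \emph{value} of a node $e$ with branches $e',e''$ is $x_e=\ip{t(e')}{t(e'')}/\tau$. A \emph{polarization} is a very ample $A$ such that $A-D$ is very ample. The datum is \emph{irreducible} if $D$ is.
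\end{defn}

After enlarging $\FF_q$, the section $t$ is fixed by Frobenius.

\begin{lem}\label{lem:realize}
The trace of a simple loop is the value of the only node of an irreducible nodal datum.
\end{lem}
\begin{proof}
Let the loop be $Z\to P$. Replacing $Z$ by $Z\times\mathbb A^1$, we may assume that its marked points are distinct. By Lemma \ref{lem:bertini} we may then assume that $Z$ is a curve. Map it to $P\times\PP^3$ so that the image is smooth except for one node, where the marked points meet. In an open subset where this image is closed, take a general complete intersection surface of large degree containing it. This surface is smooth \cite{AK}, and $L$ is admissible on it by Lemma \ref{lem:bertini}. Call it $U$. Choose a smooth compactification $Y$ in which the closure $D$ of the curve is smooth along the boundary.

We obtain (c) by blowing up. Let $U'\to U$ be a finite Galois \'etale cover on which $L_2$ has pro-$2$ geometric monodromy. Euler characteristics are independent of $\ell$. So, by the Grothendieck--Ogg--Shafarevich formula, every $L_\ell$ is tame on every curve in $U'$. It is therefore tame along every divisor at infinity \cite{KS}.

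At a point of $D\setminus U$, take coordinates $s,u$ with $D=\{u=0\}$. After $n$ blow-ups following $D$, the coordinates are $s$ and $u_n=u/s^n$. For large $n$ the boundary is $\{s=0\}$. Near the generic point of $D$, the cover $U'$ is given by a monic polynomial over $\overline\FF_p[[s,u]]$ that is separable modulo $u$. Let $\overline\FF_p((s'))$ be the splitting field of its reduction. For large $n$, Newton's lemma lifts the roots to $\overline\FF_p[[s',u_n]]$. So every $L_\ell$ is tame over $\overline\FF_p[[s',u_n]][1/s']$. By Abhyankar's lemma, its monodromy there equals its monodromy on the curve $u_n=0$. Hence the local fundamental groups of $U$ and of $D\cap U$ have the same image.
\end{proof}

\begin{lem}\label{lem:product}
Let $(Y_i,L_i,D_i,t_i)$, for $i=1,2$, be nodal data with polarizations $A_i$, and put $A=A_1\boxtimes A_2$. Let $D$ be a general member of $|A|$ restricted to $D_1\times D_2$. There is a surface $Y\subset Y_1\times Y_2$ such that $(Y,L_1\boxtimes L_2,D,t_1\otimes t_2)$ is a nodal datum polarized by $2A$.

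Above each node of $D_1$ lie $A_2\cdot D_2$ nodes of $D$ with the same value, and symmetrically for $D_2$. There are no other nodes. If $C_i$ is a component of $D_i$ and $\gamma_i=A_i\cdot C_i$, then $C=D\cap(C_1\times C_2)$ is irreducible, $2A\cdot C=4\gamma_1\gamma_2$, and
\begin{align*}
C^2&=\gamma_2C_1^2+\gamma_1C_2^2-2\gamma_1\gamma_2,\\
p_a(C)-1&=\gamma_2(p_a(C_1)-1)+\gamma_1(p_a(C_2)-1)+\gamma_1\gamma_2 .
\end{align*}
\end{lem}
\begin{proof}
A general section $h$ of $A$ meets the double curves of $D_1\times D_2$ transversally. This gives the nodes. Let $s_i$ be an equation of $D_i$. The sections
\[ h,\qquad s_1H^0(A-D_1),\qquad s_2H^0(A-D_2) \]
generate $\mathcal I_D\otimes A$. Let $Y$ be cut out by two general members of their span.

Outside $D_1\times D_2$ this linear system is an immersion, so $Y$ is smooth there. Also $Y\cap(D_1\times D_2)=D$. Two general sections of the rank $3$ bundle $\mathcal I_D/\mathcal I_D^2\otimes A$ are independent everywhere on the curve $D$. So $Y$ is smooth at the smooth points of $D$. At each of the finitely many nodes, the differentials of the sections span a plane, so $Y$ is smooth there too.

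Irreducibility, admissibility and (b) follow from Lemma \ref{lem:bertini}. Condition (c) is inherited from the factors. Since $A-D$ is globally generated on $Y$, the divisor $2A$ is a polarization. The formulas follow from adjunction for the complete intersections $C$ and $Y$.
\end{proof}

Given a nodal datum, let $j\colon U\to Y$ be the inclusion and $\cK=j_{!*}(L[2])[-2]$. This complex is pure of weight $0$ and carries a symmetric self-duality. Let $C$ be a component of $D$. The Gysin class of $t$ on $C\cap U$ extends uniquely to a class
\[ u_C\in H^2_C(Y,\cK)(1). \]
Indeed, at a boundary point $z$ we have $H^2_z(Y,\cK)=0$, and $H^3_z(Y,\cK)(1)$ has positive weights.

If $\ell\neq p$, then by (c) the section $t$ extends to a section of the pullback of $\mathcal H^0(\cK)=j_*L$ to the normalization of $C$, and $u_C$ is its Gysin image. If $C$ has $\delta_C$ nodes, the normal bundle of its normalization has degree $C^2-2\delta_C$. The self-intersection formula gives
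\begin{equation}\label{eq:self}
u_C^2/\tau=C^2-2\delta_C+2\sum_{e\in\operatorname{Sing}C}x_e\qquad(\ell\ne p).
\end{equation}
We will not need this formula for $\lambda=p$.

\subsection{Double covers}
In this subsection, fix a nodal datum in which $D$ has two components $D'$ and $D''$, meeting in $\gamma\ge1$ nodes of value $1$. Assume that $\chi(Y,\cK)$ is odd. Let $N$ be a large even absolute constant, to be specified in Step 3 below. Call an ample divisor $M$ \emph{suitable} if:
\begin{itemize}
\item[(M1)] $2M-D$ is globally generated and $H^1(Y,2M-D)=0$;
\item[(M2)] the sections of $2M-D$ restrict onto every subscheme of $Y\setminus D$ of length at most $N$;
\item[(M3)] $M\cdot D'$ and $M\cdot D''$ are at least $2p_a(D)+N$.
\end{itemize}
Choose a sign $\epsilon_e$ for each node of $D'$ and each node of $D''$. For $C\in\{D',D''\}$ put
\begin{equation}\label{eq:delta}
\Delta_C=M\cdot C-\frac{u_C^2}{2\tau}+2\sum_{e\in\operatorname{Sing}C,\ \epsilon_e=-1}x_e .
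\end{equation}
By \eqref{eq:self},
\begin{equation}\label{eq:deltal}
\Delta_C=M\cdot C+\delta_C-\tfrac12C^2-\sum_{e\in\operatorname{Sing}C}\epsilon_ex_e\qquad(\ell\ne p).
\end{equation}

\begin{prop}\label{prop:cover}
Let $M$ be suitable. There is a loop with trace $y$ such that $\Delta_{D'}\Delta_{D''}\,y^2$ is a positive rational number independent of $\lambda$. Moreover, $(\Delta_{D'}\Delta_{D''})^{-1}\in\ZZ_\ell$ for almost all $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: the family.}
View $V=H^0(Y,2M)$ as an affine space. For $f\in V$, let $\pi\colon Y_f\to Y$ be the double cover $w^2=f$. The total space of these covers is proper over $V$. It is smooth over $Y$, because $2M$ is globally generated. Let $\cG$ be the anti-invariant part of the direct image of $\cK(1)[2]$ on $V$. It is pure of weight $0$ and self-dual. Its trace at $f\in V(\FF_q)$ is
\begin{equation}\label{eq:trace}
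q^{-1}\sum_{z\in Y(\FF_q)}\cK(z)\,\eta(f(z)),
\end{equation}
where $\eta$ is the quadratic character and $\cK(z)$ is the trace of Frobenius. By (C2), this is rational and independent of $\lambda$.

Let $\Sigma\subset T^*Y$ be the singular support of the reduction modulo $2$ of an integral model of $\cK_2$ that is lisse on $U$. It has dimension $2$ \cite{Bei}. Let $B\subset V$ be the open set of $f$ with $df(z)\notin\Sigma$ at every zero $z$ of $f$. Over $B$ the family is $\Sigma$-transversal, hence locally acyclic. So $\cG_2|_B$ has lisse cohomology sheaves. They vanish in negative degrees, since $Y\setminus\{f=0\}$ is affine, and then in positive degrees by duality. Thus $\cG_2|_B$ is an orthogonal lisse sheaf.

Since $\eta$ is trivial modulo $2$, this sheaf has rank $\chi(Y,\cK)-\chi(\{f=0\},\cK)$. By transversality, the restriction of $\cK$ to the curve $\{f=0\}$ is still symmetrically self-dual \cite[Proposition 8.13]{Saito}. So its $H^1$ is symplectic and its Euler characteristic is even. Hence the rank is odd, say $n=2r+1$.

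Use the signs $\epsilon_e$, and the sign $+1$ on $D'\cap D''$, to reglue $M|_D$ at the nodes. By (M3), a general section $g$ of the new line bundle has simple zeros, all at smooth points of $D\cap U$. Its square is a section of $2M|_D$. Let $B'$ and $B''$ be the sets of $f\in B$ that restrict to $g^2$ on $D'$ and on $D''$ respectively. They are open in affine subspaces of $V$.

These two sets meet. Indeed, sections $f$ with $f|_D=g^2$ exist by (M1). A general one has $df\ne0$ at the zeros of $g$, again by (M1). It satisfies the condition defining $B$ away from $D$, by (M2) and $\dim\Sigma=2$. Fix $b_0\in B'\cap B''$.

\emph{Step 2: two invariant classes.}
Let $f\in B'$ and $C=D'$. The preimage of $C$ in $Y_f$ is the union of the curves $C_\pm=\{w=\pm g\}$. The map $\pi$ is \'etale above $C\setminus U$. So $t$ defines classes $u_\pm\in H^2_{C_\pm}(Y_f,\pi^*\cK)(1)$ as before, and $u_++u_-=\pi^*u_C$ by uniqueness. The same construction works on the family over $B'$. Hence $v'=u_+-u_-$ is a Frobenius-invariant section of $\cG$ over $B'$. Define $v''$ over $B''$ in the same way.

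The curves $C_+$ and $C_-$ meet transversally, at points where $\cK$ is lisse. They meet once above each zero of $g$, and twice above each node with $\epsilon_e=-1$. Therefore
\[ u_+\cdot u_-=\tau\Bigl(M\cdot C+2\sum_{\epsilon_e=-1}x_e\Bigr). \]
Now use $(u_+-u_-)^2=2u_C^2-4u_+\cdot u_-$, and count in the same way above $D'\cap D''$. For every $\lambda$ we get, at $b_0$,
\begin{equation}\label{eq:gram}
\ip{v'}{v'}=-4\tau\Delta_{D'},\qquad \ip{v''}{v''}=-4\tau\Delta_{D''},\qquad \ip{v'}{v''}=2\gamma\tau .
\end{equation}
In particular $v'$ and $v''$ are nonzero.

\emph{Step 3: monodromy.}
Take $\lambda=2$ and let $q\to\infty$. Choose $f$ uniformly among the $\FF_q$-points of the affine space $\{f|_{D'}=g^2\}$. The points of $D'$ contribute $1+o(1)$ to \eqref{eq:trace}. By (M1)--(M3), the values of $f$ at any $N$ points of $Y\setminus D'$ are independent and uniform.

The function $\cK(z)$ is $O(q^{1/2})$, and it is bounded outside a finite set. Also $q^{-2}\sum\cK(z)^2\to1$, because $L$ is admissible. So the first $N$ moments of the remaining sum tend to those of a standard Gaussian. By H\"older's inequality, discarding the proportion $O(1/q)$ of $f$ outside $B$ does not change the limits of the moments of order less than $N$.

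These are the limiting moments of the trace of $\cG/\langle v'\rangle$ on $B'$. The first moment is $0$, so $\Inv(B')$ is spanned by $v'$, and $\ip{v'}{v'}\ne0$. The fourth moment is $3$. By Larsen's alternative \cite{KatzL}, the geometric monodromy group of $v'^\perp$ is either finite or contains $\mathrm{SO}(v'^\perp)$.

Suppose it is finite. It is irreducible, so its normalizer in the orthogonal group is finite. Then the traces $T$ are integers, and $\cos2\pi T=1$. For even $J$, the cosine is bounded above by its Taylor polynomial of degree $2J$. Averaging gives
\[ 1\le\sum_{i\le J}(-2\pi^2)^i/i!\qquad\text{whenever }2J<N. \]
The right side tends to $e^{-2\pi^2}$. We choose $N$ large enough to make this a contradiction.

The same argument applies on $B''$. On $B$ it shows that the geometric monodromy group of $\cG_2$ contains $\mathrm{SO}_n$. By (C3), the sheaf $\cG_2|_B$ has companions. By (C2), each $\cG_\lambda|_B$ is then a coefficient object. Thus $\cG|_B$ is an admissible system. For every $\lambda$, the lines $\Inv(B')$ and $\Inv(B'')$ are spanned by $v'$ and $v''$.

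\emph{Step 4: the loop.}
Replace $B$ by a cover of degree at most $2$ that trivializes $\det\cG$. Replace $B'$ and $B''$ by the components of their preimages through a lift of $b_0$. Since $n$ is odd, the invariants of $\cG^{\otimes n}$ on $B$ are spanned by one alternating tensor $o$. Let $\iota\in\cG^{\otimes2}$ be the tensor dual to the pairing.

Only finitely many roots of unity have degree at most $n$ over $\QQ_2$. So the Chebotarev theorem gives $b'\in B'$ whose Frobenius $\Phi'$ has no root of unity as an eigenvalue on $v'^\perp$. Choose $b''\in B''$ and $\Phi''$ likewise, with both points rational over $\FF_q$. Let $\mathrm{Fr}$ be the $q$-Frobenius of $B$. We form a loop for the admissible system $\cG^{\boxtimes n}$ on $B^n$ from the three maps
\begin{align*}
B&\to B^n,& b&\mapsto(b,\mathrm{Fr}\,b,\dots,b,\mathrm{Fr}\,b,b),\\
B^r\times B'&\to B^n,&(b_1,\dots,b_r,b)&\mapsto(b_1,b_1,\dots,b_r,b_r,b),\\
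B^r\times B''&\to B^n,&(b_1,\dots,b_r,b)&\mapsto(b_1,b_1,\dots,b_r,b_r,b).
\end{align*}
They join the diagonal points $b''$ to $b'$, then $b'$ to $b_0$, then $b_0$ to $b''$. Their invariants are lines, spanned by $o$ (using $\mathrm{Fr}^*\cG\cong\cG$), by $\iota^{\otimes r}\otimes v'$ and by $\iota^{\otimes r}\otimes v''$.

At $b'$, the first vector is the tensor $o'$ obtained by applying $\Phi'^{\pm1}$ to the even-numbered factors of $o$. Expanding in an orthonormal basis gives a Pfaffian, and so
\[ \ip{o'}{\iota^{\otimes r}\otimes v'}^2=\frac{r!^2}{n!}\,\det\bigl(\Phi'-\Phi'^{-1}\mid v'^\perp\bigr)\ip oo\ip{v'}{v'} . \]
The determinant is rational and independent of $\lambda$. It is positive, because the eigenvalues of $\Phi'$ on $v'^\perp$ come in conjugate pairs on the unit circle. The same holds at $b''$. Hence the trace $y$ of the loop satisfies
\[ y^2=c\,\frac{\ip{v'}{v''}^2}{\ip{v'}{v'}\ip{v''}{v''}}=\frac{c\,\gamma^2}{4\Delta_{D'}\Delta_{D''}} \]
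by \eqref{eq:gram}, with $c\in\QQ_{>0}$ independent of $\lambda$.

Finally, $y^2/c$ is the trace of the product of the projectors onto $v'$ and $v''$. These projectors are transports of polynomials in $\Phi'$ and $\Phi''$ with fixed rational coefficients. So for almost all $\ell$ they preserve any $\pi_1(B)$-stable lattice, and $y^2/c\in\ZZ_\ell$.
\end{proof}

\subsection{Square roots near $1$}\label{ss.roots}
We apply Proposition \ref{prop:cover} through the following \emph{doubling} of a polarized irreducible datum $(Y_0,D_0,A_0)$. Define its \emph{size} to be
\[ \kappa=\max\bigl(|D_0^2|,\ p_a(D_0),\ A_0\cdot D_0\bigr). \]
Let $d\ge4$ be even. Apply Lemma \ref{lem:product} to this datum and to a pair of lines in $\PP^2$, with trivial coefficients and polarization $\mathcal O(d)$. The result is a curve $D=D'\cup D''$. Its components meet in $\gamma=A_0\cdot D_0$ nodes of value $1$, and each of them has $d$ nodes above each node of $D_0$.

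Blow up one or two general points on each component, so that both self-intersections are even. If necessary, blow up a point of $U\setminus D$ to make $\chi(Y,\cK)$ odd; this works because $L$ has odd rank. We have $D_0^2<\gamma$, since $A_0-D_0$ is ample. So Lemma \ref{lem:product} gives, for $C\in\{D',D''\}$,
\[ -4\kappa d\le C^2<0,\qquad \delta_C\le p_a(C)\le2\kappa d,\qquad p_a(D)\le5\kappa d . \]

\begin{lem}\label{lem:M}
For each integer $m\ge2p_a(D)+N$ there is a suitable $M$ with $M\cdot D''=m$. Moreover, the pairs $(M\cdot D',M\cdot D'')$ for suitable $M$ are dense in $\ZZ_p^2$.
\end{lem}
\begin{proof}
Combinations of the exceptional curves have arbitrary degrees on $D'$ and $D''$. Adding a large multiple of $p^i$ times an ample divisor proves the second claim.

In the same way, there are arbitrarily ample $A$ with $A\cdot D''=m-aD''^2$ for an integer $a\ge0$. Put $M=A+aD''$, which is ample by Nakai's criterion. For $0\le i\le2a$, the divisor $2A-D+iD''$ has degree at least $2m-\gamma\ge2p_a(D'')$ on $D''$. By induction on $i$, it has no $H^1$ and is globally generated. This gives (M1). Conditions (M2) and (M3) hold once $A$ is ample enough.
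\end{proof}

Let $\cP=\QQ_{>0}\cdot(R^\times)^2$, a subgroup of $R^\times$. Give finite-dimensional $\QQ$-vector spaces their real topology. The order of the quantifiers in the next statement matters.

\begin{prop}\label{prop:near}
Every finite-dimensional subspace $W_1\subset R$ has a neighborhood $U_1$ of $0$ with the following property. Every finite-dimensional subspace $W_2\subset R$ has a neighborhood $U_2$ of $0$ such that $1+U_1+U_2\subset\cP$. Moreover, the inverse of each element of $1+U_1+U_2$ is integral at almost all $\ell$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:simple}, \ref{lem:realize} and \ref{lem:product}, each $W_i$ lies in the span of the node values of a polarized irreducible datum $(Y_i,D_i,A_i)$. Let $\kappa_1$ be the size of the first. Choose $A_2$ so that $\gamma_2=A_2\cdot D_2$ exceeds $|D_2^2|$ and $p_a(D_2)$. By Lemma \ref{lem:product}, the product of the two data has size at most $4\kappa_1\gamma_2$. Double it. Then $D''$ has $d\gamma_2$ nodes above each node of $D_1$, and at least $d$ nodes above each node of $D_2$. These numbers are even, and the same holds for $D'$.

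On $D'$, use as many plus signs as minus signs above each node. Then $\Delta_{D'}\in\QQ_{>0}$ by \eqref{eq:deltal}. Put $c_1=4(N+14)\kappa_1$ and $s=c_1\gamma_2d$. By Lemma \ref{lem:M} and the bounds above, there is a suitable $M$ with $M\cdot D''+\delta_{D''}-D''^2/2=s$. Varying the signs on $D''$, we obtain
\[ \Delta_{D''}=s-\sum_{e\in\operatorname{Sing}D_1}a_ex_e-\sum_{e\in\operatorname{Sing}D_2}a_ex_e \]
for any even integers $a_e$ with $|a_e|\le d\gamma_2$ in the first sum and $|a_e|\le d$ in the second.

Let $d$ vary. The quotients $a_e/s$ then take all rational values bounded by $1/c_1$ in the first sum, and by $1/(c_1\gamma_2)$ in the second. The first bound does not depend on $W_2$. Proposition \ref{prop:cover} gives $\Delta_{D''}y^2\in\QQ_{>0}$ with $y\in R$. So $y\in R^\times$ and $\Delta_{D''}/s\in\cP$. It also gives the integrality.
\end{proof}

\subsection{Descent}
\begin{prop}\label{prop:descent}
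We have $R=\QQ$.
\end{prop}
\begin{proof}
Let $E=\QQ(\theta)$, with $\theta^2=-d_0$, be an imaginary quadratic field in which $2$ and $p$ are inert. Write $\mathrm N$ for the norm from $E\otimes R$ to $R$, and $\TT$ for the torus of elements of norm $1$. Let $x\in R$. Apply Proposition \ref{prop:near} with $W_1=\QQ x^2$. Replace $x$ by $\varepsilon x$, for any sufficiently small rational $\varepsilon>0$, so that $c\,d_0x^2\in U_1$ for all rational $c\in[0,1]$. Put $u=1+\theta x$. Its norm lies in $\cP$, so $z=u/\bar u$ is an element of $\TT(R)$.

\emph{Claim: if $w\in\TT(R)$ and $w^Q\in z\TT(\QQ)$ for some $Q\geq1$, then $w\in\TT(\QQ)\TT(R)^2$.}

Let $W_2\subset R$ be spanned by the coordinates, in the basis $1,\theta$, of the elements $x^iw^j$ with $0\le i\le2$ and $|j|\le Q$. Multiplying $w$ by an element of $\TT(\QQ)$ does not change $W_2$. Since $\TT(\QQ)$ is dense in the circle, we may arrange that $(-w)^Q=-\rho z$, with $\rho\in\TT(\QQ)$ as close to $1$ as we like. For rational $a\in[0,1]$ put
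\[ \phi_a=\mathrm N(1+aw),\qquad \psi_a=(1+a^Q)^{-2}\,\mathrm N\Bigl(\bar u\sum_{0\le j<Q}(-aw)^j\Bigr). \]
Then $\phi_a\psi_a=(1+a^Q)^{-2}\,\mathrm N(\bar u+a^Q\rho u)$. Hence
\[ \phi_b\psi_a=1+\Bigl(\frac{1-a^Q}{1+a^Q}\Bigr)^2d_0x^2+w_2, \]
where $w_2\in W_2$ is $O(|a-b|+|\rho-1|)$. The implied constant is uniform, because the element by which we multiplied $w$ has absolute value $1$. So for $\rho$ close to $1$ and $|a-b|$ small, both $\phi_b\psi_a$ and $\phi_a\psi_a$ lie in $\cP$. Then $\phi_b/\phi_a\in\cP$. Moving from $\phi_0=1$ in small steps, we get $\phi_1\in\cP$.

Write $\mathrm N(1+w)=cy^2$ with $c\in\QQ_{>0}$ and $y\in R^\times$. The number $c$ is a local norm from $E$ at $\infty$ and at every $\ell\ne p$. By reciprocity and Hasse's norm theorem, $c=\mathrm N(e)$ with $e\in E$. Then $w'=(1+w)/(ey)$ lies in $\TT(R)$, and $w=(e/\bar e)w'^2$. This proves the claim.

By induction, $z=\rho_iw_i^{2^i}$ for every $i$, with $\rho_i\in\TT(\QQ)$ and $w_i\in\TT(R)$. Since $\mathrm N(u)^{-1}$ is integral at almost all $\ell$, the element $z$ is a unit at almost all places. So $z$ and the $w_i$ have divisors, which are anti-invariant under conjugation. If $h$ is the class number of $E$, then $h$ times such a divisor is the divisor of an element of $\TT(\QQ)$. Choose such elements $\sigma$ for $z$ and $\sigma_i$ for $w_i$. Then
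\[ z^h/\sigma=\zeta_i\,(w_i^h/\sigma_i)^{2^i}, \]
where $\zeta_i\in\TT(\QQ)$ is a unit away from $p$. It is also a unit at the inert prime $p$, so $\zeta_i^{12}=1$. Thus $(z^h/\sigma)^{12}$ is a $2^i$-th power in the field $E\otimes\QQ_2$ for every $i$. It is therefore a root of unity there.

Return to the original $x$, with $2$-adic component $x_2$. We have shown that some power of $(1+\varepsilon\theta x_2)/(1-\varepsilon\theta x_2)$ lies in $E$, for every small rational $\varepsilon>0$. So $x_2$ is algebraic. Let $x'$ be a conjugate of $x_2$ over $E$. The ratio of the two expressions for $x'$ and $x_2$ is a root of unity in a fixed number field, for infinitely many $\varepsilon$. As a rational function of $\varepsilon$ it is therefore constant, which forces $x'=x_2$. So $x_2\in E\cap\QQ_2=\QQ$.

It remains to show that $x_2=0$ implies $x=0$. For small rational $\varepsilon$, write $1+\varepsilon x=cy^2$ with $c\in\QQ$ and $y\in R$. Then $c=y_2^{-2}$ is a rational square. So $1+\varepsilon x_\ell$ is a square in $\QQ_\ell$ for an $\ell$-adically dense set of $\varepsilon$. This forces $x_\ell=0$.
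\end{proof}

\subsection{Proof of Theorem \ref{thm:loops}}\label{ss.p}
Let $x$ be the trace of a simple loop. By Proposition \ref{prop:descent}, its components $x_\ell$ all equal one rational number. We must show that $x_p$ equals it too. Realize $x$ by Lemma \ref{lem:realize}, and double the datum with $d\,x_\ell\in\ZZ$. Fix the signs on $D'$. On $D''$, take all signs $+1$ or all signs $-1$. By \eqref{eq:delta},
\[ \Delta_{D'}=m'+b_\lambda,\qquad\Delta_{D''}=m+a^\pm_\lambda,\qquad a_\lambda^--a_\lambda^+=2d\,x_\lambda . \]
Here $m'=M\cdot D'$ and $m=M\cdot D''$, while $a_\lambda^\pm$ and $b_\lambda$ do not depend on $M$. By \eqref{eq:deltal}, $a^\pm_\ell$ and $b_\ell$ are integers.

In Proposition \ref{prop:cover} we now know that $y_\ell\in\QQ$, and $y_p$ lies in $\QQ_p^{\rm ur}$. So the $p$-adic valuations of
\[ (m'+b_p)(m+a_p^\pm)\qquad\text{and}\qquad(m'+b_\ell)(m+a_\ell^\pm) \]
have the same parity. By Lemma \ref{lem:M} and continuity, this holds for all $(m',m)\in\ZZ_p^2$ at which neither expression vanishes. Fix $m'$ and let $m$ approach $-a_\ell^\pm$. The second valuation takes both parities arbitrarily close to this point, so the first does too. Hence $a_p^\pm=a_\ell^\pm$, and $x_p=x_\ell$. Lemma \ref{lem:simple} gives the result for all loops.\qed

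\section{Statement of main theorem}\label{s.statement}

\subsection{Integral models and realizations}
Let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $\mathfrak g=\operatorname{Lie}G$. Fix a level $K=\prod K_\lambda$ that preserves a lattice in $\mathfrak g$ and acts trivially on it modulo some integer $\ge3$. For almost all $p$ and each place $v\mid p$ of the reflex field, $\Sh_K(G,X)$ has a smooth quasi-projective integral canonical model $\sS$, with special fiber $\sS_v$. We use the following facts, all valid for almost all $p$. The first three are proved in \cite{BST,MY}, building on work of Esnault--Groechenig.
\begin{itemize}
\item[(S1)] The canonical $G(\QQ_\ell)$-local systems extend to $\sS$ for $\ell\ne p$. The canonical $G(\QQ_p)$-local system is crystalline on the generic fiber of the formal completion. This gives tensor functors $\cV_\lambda$ from $\Rep(G_{\QQ_\lambda})$ to lisse sheaves, or to convergent $F$-isocrystals, on $\sS_v$. A given morphism of Shimura data extends to the models, compatibly with these functors.
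\item[(S2)] Up to a Tate twist, $\cV_p(\mathfrak g)$ comes from a Fontaine--Laffaille module $(\mathcal M,\nabla,\Fil,\varphi)$. Its Kodaira--Spencer map is injective at every point of $\sS_v$.
\item[(S3)] The $\mu$-ordinary locus $\sS_v^{\rm ord}$ is open and dense. At each of its geometric points, $\varphi$ has the form $\mu(p)\sigma$, where $\mu$ is a Hodge cocharacter that is dominant for a Borel subgroup over $\ZZ_p$. Every point of $\sS_v^{\rm ord}(\FF_q)$ lifts to a special point in $\sS(W(\FF_q))$.
\item[(S4)] Suppose that every $\QQ$-simple factor of $G$ has real rank at least $2$. Then $\cV_p$ is overconvergent, and the $\cV_\ell$ have Zariski-dense geometric monodromy on each component of $\sS_v$. For $\xi\in\Rep(G)$, the Frobenius polynomials of $\cV_\lambda(\xi)$ are rational and independent of $\lambda$, including $\lambda=p$. See \cite{KP} and \cite[Theorem 1.1 and \S\S4--5]{HKKP}.
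\end{itemize}
On smooth varieties, restriction of $F$-isocrystals to dense open subsets is fully faithful. So is the functor from overconvergent to convergent $F$-isocrystals \cite[\S5]{KedN}. We use both facts freely.

We apply (S4) only to the following auxiliary groups. Let $n_0$ be the order of the automorphism group of the absolute root system of $G$. Fix more than $2^{n_0}$ totally real cyclic fields of degree $n_0$. Choose them with pairwise coprime conductors, and disjoint from the fields of definition of the simple factors of $G$. For each such \emph{auxiliary field} $F$, the diagonal embeds $(G,X)$ in a Shimura datum for $G'=\Res_{F/\QQ}G_F$, and $G'$ satisfies the hypothesis of (S4). Choose a level for $G'$ as above that contains $K$.

From now on, $p$ is odd and large enough that the facts above hold for $G$ and for these finitely many groups $G'$. Every representation of $G$ is a summand of the restriction of a representation of $G'$. So $\cV_p$ is overconvergent for $G$ as well.

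\subsection{Isogenies}
For $g\in G(\mathbb A_f)$, let $\sT=\sT_g$ be the normalization of $\sS\times\sS$ in the Hecke correspondence $\Sh_{K\cap gKg^{-1}}$. Let $a,b\colon\sT\to\sS$ be the projections. On the generic fiber, the pullbacks of the canonical local systems by $a$ and $b$ are canonically isomorphic. So a lift to characteristic $0$ of a closed point $w\in\sT_v$ gives isomorphisms between the realizations of $a(w)$ and $b(w)$. At $p$, one applies $D_{\rm crys}$.

\begin{lem}\label{lem:theta}
These isomorphisms $\theta_\lambda(w)$ do not depend on the lift. If an irreducible variety $Z$ maps to $\sT_v$, then on some smooth alteration of $Z$ there are tensor isomorphisms $\theta_\lambda\colon a^*\cV_\lambda\to b^*\cV_\lambda$ with these values at closed points.
\end{lem}

The proof is in \S\ref{ss.hecke}. Let $k$ be finitely generated over the residue field of $v$, and let $x,y\in\sS_v(k)$. Spread them out to maps $f_x,f_y\colon Z\to\sS_v$, where $Z$ is smooth and connected with function field $k$.

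\begin{defn}
Let $\II_\lambda(x,y)$ be the $\QQ_\lambda$-scheme of tensor isomorphisms $f_x^*\cV_\lambda\to f_y^*\cV_\lambda$. An \emph{isogeny} from $x$ to $y$ is a $\bar k$-point of some $\sT_g$ above $(x,y)$. A family in $\prod_\lambda\II_\lambda(x,y)(\QQ_\lambda)$ is \emph{induced} by this isogeny if it agrees with $(\theta_\lambda)$ over a finite extension of $k$.
\end{defn}

Since $\sT_g$ is flat, $x$ and $y$ are isogenous exactly when they have Hecke-related lifts to a valuation ring of mixed characteristic.

\subsection{Main theorem}
\begin{thm}\label{thm:main}
Let $x,y\in\sS_v^{\rm ord}(k)$, and suppose that $\II_\lambda(x,y)(\QQ_\lambda)\ne\emptyset$ for every $\lambda$. After a finite extension of the constant field of $k$, there are an affine $\QQ$-variety $\II(x,y)$ and isomorphisms $\II(x,y)_{\QQ_\lambda}\cong\II_\lambda(x,y)$ with the following properties.
\begin{enumerate}
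\item $\II(x,x)$ is a reductive group whose real points are compact, and $\II(x,y)$ is a torsor under it.
\item A family in $\prod_\lambda\II_\lambda(x,y)(\QQ_\lambda)$ is induced by an isogeny if and only if it comes from $\II(x,y)(\QQ)$.
\end{enumerate}
\end{thm}

\section{Proof of the main theorem}\label{s.proof}

\subsection{Hecke correspondences modulo $p$}\label{ss.hecke}
\begin{proof}[Proof of Lemma \ref{lem:theta}]
For $\ell\ne p$, the isomorphism extends from the generic fiber because $\sT$ is normal. For $\lambda=p$, applying $D_{\rm dR}$ gives a horizontal isomorphism $\theta_{\rm dR}$ between the realizations of $a^*\cV_p$ and $b^*\cV_p$ on the rigid generic fiber of $\sT$. On the tube of $w$, both connections are trivial. This tube is connected, since the complete local ring at $w$ is normal. So $\theta_{\rm dR}$ is constant on it, which proves the first claim.

Choose a strictly semistable alteration $\sT'\to\sT$ over a finite extension with uniformizer $\varpi$ \cite[Theorem 6.5]{dJ96}. Some smooth alteration of $Z$ maps to a component $Y$ of its special fiber. So it suffices to construct $\theta_p$ on $Y$. Let $Y^\circ\subset Y$ be the open set where $\sT'$ is smooth. There $\theta_{\rm dR}$ defines a morphism of convergent isocrystals. Its values are $\varphi$-invariant, so it is a morphism of $F$-isocrystals. By full faithfulness it extends to a morphism $\theta_p$ on $Y$.

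It remains to check the values outside $Y^\circ$. Locally, $\sT'$ is \'etale over $\{u_1\cdots u_r=\varpi\}\subset\mathbb A^n$, with $Y=\{u_1=0\}$. The coordinates $u_2,\dots,u_n$ define a smooth formal lift of $Y$. They identify the tube of $Y$ in $\sT'$ with the region $|u_2\cdots u_r|>|\varpi|$ in the generic fiber of this lift. This region is connected and meets every residue disc. The horizontal maps $\theta_p$ and $\theta_{\rm dR}$ agree on the tube of $Y^\circ$, so they agree on the whole region.
\end{proof}

The next lemma is a form of the uniqueness in Serre--Tate theory.

\begin{lem}\label{lem:rigid}
Let $Z$ be smooth and connected, and let $f,f'\colon Z\to\sS_v^{\rm ord}$ agree at a closed point $c$. Suppose there is an isomorphism $t\colon f^*\cV_p\to f'^*\cV_p$ that is the identity at $c$. Then $f=f'$.
\end{lem}
\begin{proof}
By (S3), the Hodge and Newton polygons of a suitable power $\varphi^r$ on $\mathcal M$ are constant and equal. So over the perfection of $Z$, the crystals $f^*\mathcal M$ and $f'^*\mathcal M$ are direct sums of twists of unit-root crystals for $\varphi^r$ \cite[\S\S2.4--2.5]{KatzS}. There $t$ is an isomorphism of the corresponding $p$-adic local systems. It matches the lattices at $c$, hence everywhere. Since $Z$ is reduced, $t$ is an isomorphism of crystals on $Z$ itself. The Frobenius pullback of $\Fil$ modulo $p$ is determined by $\varphi$ and the lattice. So $t$ preserves $\Fil$ modulo $p$.

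Restrict to a formal arc through $c$, with parameter $s$, and suppose that $f\equiv f'$ modulo $s^n$ for some $n\ge1$. Take formal coordinates $u$ on $\sS$ at $f(c)$, and a basis of $\mathcal M$ adapted to $\Fil$. Lift $f$ and $f'$ to tuples $\tilde f,\tilde f'$ in $sW(\overline\FF_p)[[s]]$ with $\tilde f'\equiv\tilde f+s^n\xi$ modulo $s^{n+1}$. Let $\Psi(u)$ be the fundamental solution of $\nabla$ with $\Psi(0)=1$. Since $t$ is horizontal,
\[ t=\Psi(\tilde f')\Psi(\tilde f)^{-1}\equiv1-s^nA_\xi\pmod{s^{n+1}}, \]
where $A_\xi$ is the connection matrix at $0$ in the direction $\xi$. So $A_\xi$ preserves $\Fil$ modulo $p$, and (S2) gives $\xi\equiv0$ modulo $p$. By induction, $f=f'$ on every such arc. Hence $f=f'$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $w\in\sT_v$ be a closed point with $a(w)$ and $b(w)$ both $\mu$-ordinary. Let $f\colon Z\to\sS_v$ be a map from an irreducible variety, with $f(c)=a(w)$. Then there are a smooth connected $Z'$, a dominant generically finite map $Z'\to Z$, and a lift $Z'\to\sT_v$ of $f$, such that some point $c'$ above $c$ maps to $w$ and the $\theta_\lambda$ are defined on $Z'$.
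\end{lem}
\begin{proof}
Suppose that $a$ contracts an irreducible curve through $w$. On an alteration of this curve, $\theta_p\circ\theta_p(w)^{-1}$ identifies the constant isocrystal of $b(w)$ with $b^*\cV_p$. By Lemma \ref{lem:rigid}, $b$ contracts the curve too. This is impossible, because $\sT\to\sS\times\sS$ is finite.

So $a$ is quasi-finite near $w$. Every component of $\sT$ dominates a component of the normal scheme $\sS$. By Chevalley's criterion, $a$ is universally open near $w$. Hence some component of $Z\times_\sS\sT$ through $(c,w)$ dominates $Z$. Apply Lemma \ref{lem:theta} to it.
\end{proof}

\subsection{Closed points}\label{ss.closed}
Fix an isomorphism $\overline\QQ_p\cong\CC$ that induces $v$. Let $x_0\in\sS_v^{\rm ord}(\FF_q)$, and choose a special lift $[h_x,g_x]$. This identifies the \'etale realizations of the lift with the standard fiber functor of $G$. Let $T_x$ be the Mumford--Tate torus of $h_x$, and $\mu_x$ its Hodge cocharacter.

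After enlarging $\FF_q$, the reciprocity law gives $\gamma_x\in T_x(\QQ)$ that acts as Frobenius in every realization. At $p$, this means that $D_{\rm crys}(\gamma_x)$ is the linearized Frobenius. The local Galois representation at $p$ takes values in $T_x$ and is determined by $\mu_x$ and $\gamma_x$. See the last lemma of \cite[\S5]{HKKP} and its proof. We use the same notation for a second point $y_0$.

\begin{lem}\label{lem:closed}
Suppose that the realizations of $x_0$ and $y_0$ are isomorphic for every $\lambda$. Let $J=\{\alpha\in G:\alpha\gamma_x\alpha^{-1}=\gamma_y\}$.
\begin{enumerate}
\item Every point of $J$ carries $h_x$ to $h_y$, and $J$ is a torsor under $I=Z_G(T_x)$.
\item $J_{\QQ_\lambda}=\II_\lambda(x_0,y_0)$ for every $\lambda$.
\item $J(F)\ne\emptyset$ for some auxiliary field $F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The Newton cocharacter $\nu_x$ is determined by the $p$-adic valuations of the eigenvalues of $\gamma_x$. It is the average of the $\Gal_{\QQ_p}$-conjugates of $\mu_x$. Take a maximal torus containing $T_x$, and any Weyl chamber containing $\nu_x$. Since $x_0$ is $\mu$-ordinary, $\nu_x$ is also the average of the dominant representatives of these conjugates. Each conjugate is at most its dominant representative in the dominance order. So all of them are dominant.

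This holds for every chamber containing $\nu_x$. Therefore $\mu_x$ is central in $Z_G(\nu_x)$, and it is determined within its conjugacy class by $\nu_x$. So points of $J$ carry $\mu_x$ to $\mu_y$. As $J$ is defined over $\QQ$, they also match all Galois conjugates of these cocharacters. Taking $y_0=x_0$ gives $Z_G(\gamma_x)=Z_G(T_x)$.

(2) This is clear for $\lambda\ne p$. By (1), points of $J$ intertwine the local Galois representations at $p$. Conversely, the argument for (1) shows that an isomorphism of the $G$-$F$-isocrystals preserves the Hodge filtrations of the lifts. So it comes from an isomorphism of Galois representations, and this carries $\gamma_x$ to $\gamma_y$.

(3) First, $J(\RR)\ne\emptyset$. Indeed, after conjugating by $G(\RR)$ we may assume $h_x=h_y$. Then $\gamma_x$ and $\gamma_y$ lie in the compact connected centralizer of $h_x$. They are conjugate in its complexification, hence in the group itself.

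So the class of $J$ lies in the set $\ker^1(\QQ,I)$ of locally trivial classes. For a number field $F$, the set $\ker^1(F,I)$ is dual to $\ker^1(F,Z(\hat I))$, and restriction is dual to corestriction \cite[\S4]{Kot}. Let $L$ be the splitting field of a maximal torus of $I$. Its degree divides $n_0$, so it has at most $2^{n_0}$ subfields. Some auxiliary field $F$ is therefore disjoint from $L$.

A class in $\ker^1(F,Z(\hat I))$ vanishes over $LF$. So it is inflated from $\Gal(LF/F)=\Gal(L/\QQ)$. It is thus the restriction of a class over $\QQ$ that is killed by $n_0=[F:\QQ]$, and its corestriction is zero. Hence restriction to $F$ kills $\ker^1(\QQ,I)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}-(1)}
Shrink $Z$ so that $f_x$ and $f_y$ map to $\sS_v^{\rm ord}$. Extend the constants so that $Z$ has a rational point $c$ and \S\ref{ss.closed} applies to $x_0=f_x(c)$ and $y_0=f_y(c)$. Taking the fiber at $c$ embeds $\II_\lambda(x,y)$ in $J_{\QQ_\lambda}$. We show that the image is defined over $\QQ$ and independent of $\lambda$.

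Choose $F$ as in Lemma \ref{lem:closed}-(3). Let $G'=\Res_{F/\QQ}G_F$, with integral model $\sS'$. Let $V$ be the irreducible representation of $G'$ whose highest weight is the sum of the positive roots. This weight is Galois-invariant and lies in the root lattice, so $V$ is defined over $\QQ$. It is faithful and self-dual. By Weyl's formula its dimension $n$ is a power of $3$, so it is orthogonal. By (S4) and (C3),
\[ L=\mathcal{H}om\bigl(\mathrm{pr}_1^*\cV(V),\mathrm{pr}_2^*\cV(V)\bigr) \]
is an admissible system on the geometric component of $\sS'_v\times\sS'_v$ through $(x_0,y_0)$. The pair $(f_x,f_y)$ maps $Z$ to this component. Let $P_Z$ be the projector onto $\Inv(Z)$ in the fiber at $c$. Since $V$ is faithful, a point $\alpha$ of $J_{\QQ_\lambda}$ lies in $\II_\lambda(x,y)$ if and only if $P_Z\alpha=\alpha$.

Let $\mathcal E\subset\End(V)$ be the $\QQ$-span of $J(F)\subset G'(\QQ)$. For each $\lambda$, we view $\mathcal E_\lambda=\mathcal E\otimes\QQ_\lambda$ inside the fiber of $L_\lambda$ at $c$. The set $J(F)$ is Zariski-dense in the irreducible variety $\Res_{F/\QQ}J_F$, because $I$ is connected. So $J\subset\mathcal E$, and $\mathcal E$ has a basis $\alpha_1,\dots,\alpha_m\in J(F)$ with all $\ip{\alpha_i}{\alpha_j}\ne0$.

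Each $\alpha_i$ carries $h_x$ to $h_y$. So it places the two special lifts on a Hecke correspondence for $G'$. The reduction $w_i$ of the resulting point satisfies $\theta_\lambda(w_i)=\alpha_i$. Apply Lemma \ref{lem:lift} to $w_i$ and the inclusion of a component of $\sS'_v$. This gives a smooth connected $W_i\to\sS'_v\times\sS'_v$ through $(x_0,y_0)$, whose first projection is dominant onto that component. The monodromy of the first factor is then Zariski-dense in $G'$. So $\Inv(W_i)$ is the line spanned by $\theta_\lambda$, whose value at the marked point is $\alpha_i$.

The loop formed by $Z$, $W_i$ and $W_j$ at $(x_0,y_0)$ has trace $n^{-2}\ip{P_Z\alpha_i}{\alpha_j}\ip{\alpha_i}{\alpha_j}$. By Theorem \ref{thm:loops}, the symmetric form
\[ \beta(\alpha,\alpha')=\ip{\alpha-P_Z\alpha}{\alpha'} \]
on $\mathcal E$ is therefore $\QQ$-valued and independent of $\lambda$. Let $\mathcal E_0$ be its radical.

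We claim that $\mathcal E_0\otimes\QQ_\lambda$ is the space of vectors in $\mathcal E_\lambda$ fixed by $P_Z$. Extend scalars to $\CC$. Use a point of $\II_\lambda(x,y)$ to identify the realizations of $x$ and $y$. Then $\mathcal E_\CC$ becomes the span of $Z_{G'}(\gamma_x)$ in $\End(V_\CC)$. The geometric monodromy group $H\subset G'_\CC$ of $x$ acts on $\End(V_\CC)$ by conjugation.

The group $H$ is reductive, and it is normalized by the semisimple element $\gamma_x$. Let $\Gamma$ be the algebraic group generated by $\gamma_x$. Choose nested maximal compact subgroups of the reductive groups $\Gamma\subset H\Gamma\subset G'_\CC$. The largest preserves a real form of $V_\CC$ on which the pairing is definite. Both $H$ and $Z_{G'}(\Gamma)$ are defined over $\RR$ for this compact form. So $\mathcal E_\CC$ is the complexification of a subspace of a Euclidean space, and $P_Z$ is the complexification of an orthogonal projector. On the real subspace,
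\[ \beta(\alpha,\alpha)=\|\alpha-P_Z\alpha\|^2 . \]
This proves the claim. It also shows that $\ip{\ }{\ }$ is nondegenerate on $\mathcal E$.

Put $\II(x,y)=J\cap\mathcal E_0$. By the claim, $\II(x,y)_{\QQ_\lambda}=\II_\lambda(x,y)$ for every $\lambda$. In the same way we get $\II(x,x)\subset I$. This is a subgroup, and $\II(x,y)$ is a torsor under it, since both statements hold over $\QQ_\ell$. The group $I(\RR)$ is compact, so $\II(x,x)$ is reductive and has compact real points.\qed

\subsection{Proof of Theorem \ref{thm:main}-(2)}
Let $\alpha\in\II(x,y)(\QQ)$, and let $(t_\lambda)$ be the corresponding family of isomorphisms over $Z$. As above, $\alpha\in G(\QQ)$ gives a closed point $w$ on a Hecke correspondence $\sT$ for $G$. This point lies above $(x_0,y_0)$, and $\theta_\lambda(w)=\alpha$. Lemma \ref{lem:lift} gives $Z'\to Z$ and a lift $\tilde f\colon Z'\to\sT_v$ of $f_x$ with $\tilde f(c')=w$.

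The maps $b\circ\tilde f$ and $f_y$ agree at $c'$. Also $t_p\circ\theta_p^{-1}$ is an isomorphism between their $G$-$F$-isocrystals, and it is the identity at $c'$. By Lemma \ref{lem:rigid}, the two maps agree near $c'$. So the generic point of $Z'$ gives an isogeny from $x$ to $y$. Since $\theta_\lambda$ and $t_\lambda$ agree at $c'$, they are equal.

Conversely, suppose that $(t_\lambda)$ is induced by an isogeny. Since $\sT$ is finite over $\sS\times\sS$, the isogeny specializes to a point $w$ above $(x_0,y_0)$ with $\theta_\lambda(w)=t_\lambda(c)\in J(\QQ_\lambda)$. Map $w$ to the corresponding Hecke correspondence for $G'$. As before, Lemma \ref{lem:lift} gives a variety $W$ whose invariants are spanned by $t_\lambda(c)$.

Apply Theorem \ref{thm:loops} to the loops formed by $W$, $W_i$ and $W_j$. It shows that the rank one form
\[ (\alpha,\alpha')\longmapsto\ip{\alpha}{t_\lambda(c)}\ip{t_\lambda(c)}{\alpha'} \]
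on $\mathcal E$ is rational and independent of $\lambda$. The pairing on $\mathcal E$ is nondegenerate, so the same holds for the line spanned by $t_\lambda(c)$. The map $J\to\PP(\mathcal E)$ is an immersion, because $G'$ has trivial center. So the $t_\lambda(c)$ all equal one point of $J(\QQ)$. This point lies in $\II(x,y)$.\qed

\subsection{Proof of Corollary \ref{cor:intro}}
(1) Shrink $Z$ so that both maps land in $\sS_v^{\rm ord}$. For $\xi\in\Rep(G)$, a power of Frobenius at each closed point acts on $f_x^*\cV_\lambda(\xi)$ through the element $\xi(\gamma_x)$ of \S\ref{ss.closed}. In fact no power is needed. The element of $G(\QQ)$ given by the reciprocity law lies in $I$, and its image in $I/T_x$ has finite order, so it is trivial by neatness. Hence these objects are compatible. They are pure of weight $0$, because $T_x(\RR)$ is compact.

Since $G$ is semisimple, the geometric monodromy group of $f_x^*\cV_\ell$ is Zariski-dense. For any other $\lambda$, the geometric monodromy group is then a reductive subgroup without invariants in any nontrivial irreducible representation of $G$. So it is all of $G$.

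By either hypothesis, $\gamma_x$ and $\gamma_y$ are geometrically conjugate at every closed point of $Z$. By (C2), $f_x^*\cV_\lambda(\xi)\cong f_y^*\cV_\lambda(\xi)$ for every $\lambda$ and every irreducible $\xi$ over $\overline\QQ_\lambda$. So the joint monodromy group in $G\times G$ is the graph of an automorphism that fixes every irreducible representation. Such an automorphism is inner. Thus $\II_\lambda(x,y)$ is a single point for every $\lambda$, and this point is $\QQ_\lambda$-rational. By Theorem \ref{thm:main}, $\II(x,y)=\operatorname{Spec}\QQ$, and its point is induced by an isogeny.

(2) If the joint monodromy group of two of the points is not $G\times G$, then by Goursat's lemma it is the graph of an automorphism. In type $E_7$ this automorphism is inner, so the two points are isogenous by (1). Hence the joint monodromy group of $x_1,\dots,x_m$ surjects onto every pair of factors of $G^m$. Since $G$ is perfect, it is all of $G^m$.\qed

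\end{document}
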